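# Universal profile and generic single-point gradient blow-up for a Hamilton–Jacobi equation with $p$-Laplacian diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe boundary gradient blow-up for $u_t=\Delta_pu+|\nabla u|^q$, $q>p>2$, in an arbitrary smooth bounded domain of $\mathbb R^n$. No symmetry, monotonicity or lower bound on the gradient is assumed. At every blow-up point of every solution, $(\partial_\nu u)^{-(q-p)}$ has a Taylor expansion of first order in time and second order in space, which governs the space-time profile of $\nabla u$. For an open and dense subset of the blow-up initial-boundary data, in the $C^2$ norm, the gradient blows up at exactly one point, at the rate $(T-t)^{-1/(q-p)}$, with an explicit anisotropic profile. Single-point blow-up was previously known for symmetric planar examples, with no information on the rate or on the tangential profile.

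## 1. Introduction

### 1.1. Problem and main results

This paper is about the singularities that form in finite time in the problem

$$
\begin{cases}
u_t=\Delta_pu+|\nabla u|^q,& x\in\Omega,\ t>0,\\
u(x,t)=\varphi(x),& x\in\partial\Omega,\ t>0,\\
u(x,0)=\varphi(x),& x\in\Omega,
\end{cases}\tag{1.1}
$$

where $\Delta_pu=\nabla\cdot(|\nabla u|^{p-2}\nabla u)$. We always assume that $q>p>2$, that $\Omega\subset\mathbb R^n$, $n\ge2$, is a bounded domain with $C^\infty$ boundary, and that $\varphi\in X:=C^k(\overline\Omega)$, where $3\le k\le\infty$ is fixed. We write $g=\varphi|_{\partial\Omega}$. The distance to $\partial\Omega$ is $d$, the projection onto $\partial\Omega$ is $\pi$, and $\nu$ is the inner unit normal.

Attouchi [1] showed that (1.1) has a unique maximal Lipschitz solution, and that its existence time $T=T(\varphi)$ is finite for large data. In that case $u$ stays bounded, and the gradient blow-up (GBU) set

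$$\Sigma=\Sigma(\varphi)=\Big\{x_0\in\overline\Omega;\ \limsup_{(x,t)\to(x_0,T)}|\nabla u(x,t)|=\infty\Big\}$$

is a nonempty compact subset of $\partial\Omega$.

For linear diffusion ($p=2$), single-point GBU was obtained for symmetric planar solutions by Li and Souplet [9] and Esteve [6]. Porretta and Souplet [13] found the tangential profile of such solutions on a flat boundary when $q\le3$. Filippucci, Pucci and Souplet [7] found the normal profile of general solutions. Attouchi and Souplet [3] obtained the rate for time-increasing solutions in convex domains when $q<3$. In one dimension there is a complete classification, due to Mizoguchi and Souplet [12].

For $p>2$ much less is known. Rates have been studied in one dimension (see the references in [2]). In two dimensions, Attouchi and Souplet [2] constructed symmetric monotone solutions with a single GBU point. They use the boundary values $\mu x_2$ with $\mu>0$, which keep $|\nabla u|$ away from zero, and they leave the case $\mu=0$ open. These examples lead to the following question:

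> *Where, how fast and with which profile does the gradient blow up, for an arbitrary solution and for a typical one?*

To state our answer, set

$$\beta=\frac1{q-p+1},\qquad \kappa=1-\beta,\qquad U(y)=\frac{p-1}{q-p}\Big(\frac{y}{(p-1)\beta}\Big)^{\kappa}.$$

The function $U$ is the singular one-dimensional steady state. The central quantity is

$$h(x,t)=\frac{p-1}{q-p}\,\big(\partial_\nu u(x,t)\big)_+^{-(q-p)}\in[0,\infty],\qquad x\in\partial\Omega .\tag{1.2}$$

At $t=T$, $\partial_\nu u$ means the lower limit of the difference quotients. The normalization is such that $U(a)=h$ exactly when $U'(a)=(\partial_\nu u)_+$. Near a point $x_0\in\partial\Omega$, we denote by $x'\in\mathbb R^{n-1}$ the geodesic normal coordinates of $\pi(x)$ centered at $x_0$.

**Theorem 1.1.** *Let $\varphi\in X$ with $T<\infty$.*

*(i) For each $x_0\in\Sigma$ there are a number $\theta=\theta(x_0)\ge0$ and a nonnegative quadratic form $Q=Q_{x_0}$ such that, as $(x,t)\to(x_0,T)$,*

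$$h(x,t)=\theta\,(T-t)+Q(x')+o\big(T-t+|x'|^2\big),\qquad x\in\partial\Omega,\tag{1.3}$$

$$\nabla u(x,t)=U'\Big(d(x)+U^{-1}\big(h(\pi x,t)\big)\Big)\,\big(\nu(x_0)+o(1)\big),\qquad x\in\Omega.\tag{1.4}$$

*(ii) The function $\theta$ is continuous on $\Sigma$. With $\theta_*=\min_\Sigma\theta$,*

$$\lim_{t\to T}\,(T-t)^{\frac1{q-p}}\|\nabla u(t)\|_\infty=\Big(\frac{p-1}{(q-p)\theta_*}\Big)^{\frac1{q-p}}\in(0,\infty].\tag{1.5}$$

Thus $(T-t)^{-1/(q-p)}$ is the slowest possible rate. It is also the usual one.

**Theorem 1.2.** *(i) The set of $\varphi\in X$ with $T<\infty$ and $\theta_*>0$ is open for the $C^2$ norm.*

*(ii) Let $\varphi\in X$. For almost every $\lambda>0$, either $T(\lambda\varphi)=\infty$ or $\theta_*(\lambda\varphi)>0$.*

*(iii) If $T<\infty$ and $u_t\ge0$ near $\partial\Omega\times\{T\}$, then $\theta_*>0$.*

We call the blow-up **simple** if $\Sigma$ is a single point $x_0$, $\theta(x_0)>0$, and $Q_{x_0}$ is positive definite. In that case (1.3)–(1.4) read

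$$\nabla u(x,t)\sim\Big[\frac{d(x)}{(p-1)\beta}+\Big(\frac{q-p}{p-1}\big(\theta(T-t)+Q(x')\big)\Big)^{1/\kappa}\Big]^{-\beta}\nu(x_0).$$

**Theorem 1.3.** *(i) For the $C^2$ norm, the set of data with simple blow-up is open in $X$ and dense in $\{\varphi\in X;\ T(\varphi)<\infty\}$.*

*(ii) For all $\varphi$ outside a meagre subset of $X$, with its own $C^k$ topology, either $T=\infty$, or $\Sigma$ is a single point and $\theta_*>0$.*

Simple blow-up also occurs with zero boundary values.

**Theorem 1.4.** *Let $\Omega$ be the unit ball and $g=0$. Assume that, on each sphere $\{|x|=r\}$, $\varphi$ is a nondecreasing function of $x_n$. If $T<\infty$ and $\Sigma\ne\partial\Omega$, then $\Sigma=\{e_n\}$ and $Q_{e_n}$ is positive definite. Moreover, among all data vanishing on $\partial\Omega$, those with simple blow-up form a nonempty open set for the $C^2$ norm.*

We point out the limits of these results. In Theorem 1.3 the boundary values vary together with $\varphi$. With $g=0$ fixed, Theorem 1.2 shows that the rate is generic, but we do not know whether single-point blow-up is. The natural approach would need backward uniqueness for a degenerate linearized equation. The density of the condition $Q>0$ is proved only for the $C^2$ norm. Finally, the assumption $p>2$ is used in the proof, and the case $p=2$ is not covered.

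Theorem 1.1 is proved in Sections 2–6, and Theorems 1.2–1.4 in Sections 7–9. Two appendices contain a computation and a linear regularity lemma.

### 1.2. Outline of proof

(a) *First-order profile* (Section 3). Rescaling near the boundary leads to a Liouville theorem in a half-space. This is the strategy of [7] for $p=2$. The strong comparison principle used there is unavailable at critical points, and we use the scaling to exclude them.

(b) *Expansion in space* (Section 4). At distance $r$ from the boundary, the natural time scale is $r^{2+(p-2)\beta}\ll r^2$. Hence $u_t$ does not affect the second-order expansion in space, and the problem is elliptic to that order. We linearize around a singular steady state, as is done in [12] in one dimension. We then compare with solutions of a Bessel-type equation at each scale, in the spirit of [5, 14, 17]. Barriers carry the estimates across the boundary layer.

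(c) *Comparison of two solutions* (Section 5). The difference of two solutions is almost constant near a GBU point, outside the boundary layer. This gives a formula for the variation of $h$. Applied to time translates, the formula proves Theorem 1.1.

(d) *Genericity* (Sections 7–8). The map $\lambda\mapsto T(\lambda\varphi)$ is monotone, and $\theta_*>0$ wherever it is differentiable. This use of almost everywhere differentiability is modelled on Struwe's monotonicity trick [15]. A small dip in the data then selects one GBU point and makes $Q$ definite. For generic blow-up in the one-dimensional semilinear heat equation, see [8].

## 2. Well-posedness and interior regularity

**Notation.** We put $\sigma=(p-2)\beta$ and $\gamma=\min(\beta,\kappa,\sigma)$. We fix $M$, and all data satisfy $\|\varphi\|_{C^2}\le M$. The positive constants $C,c,r_0,\alpha$ depend only on $p,q,\Omega,M$. The small radius $r_0$ and the small exponent $\alpha\le\gamma$ will be decreased finitely many times.

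The following facts are Theorems 1.1, 1.2, 1.4 and Proposition 2.1 of [1].

**Proposition 2.1.** *(i) Problem (1.1) has a unique maximal weak solution in $L^\infty_{loc}([0,T);W^{1,\infty}(\Omega))$, and $T\ge4t_M$ for some $t_M=t_M(p,q,\Omega,M)>0$. If $T<\infty$, then $\|\nabla u(t)\|_\infty\to\infty$ as $t\to T$.*

*(ii) The comparison principle holds for weak sub- and supersolutions that are Lipschitz in $x$.*

*(iii) $|\nabla u|\le Cd^{-\beta}$ in $\Omega\times(0,T)$.*

*(iv) If $0\not\equiv\varphi\ge0$ and $g=0$, then $T(\lambda\varphi)<\infty$ for large $\lambda$.*

By comparison, two solutions satisfy $|u-\tilde u|\le\|\varphi-\tilde\varphi\|_\infty$. We also have

$$|u_t|\le C,\qquad u\ge\varphi-Cd.\tag{2.1}$$

The first bound follows by comparison with $\varphi\pm Ct$ and then with time translates, as in [2, Lemma 3.4]. The second follows from the subsolution $\varphi-C(d-d^2/2d_0)$ in $\{d<d_0/2\}$, with $d_0$ small. In particular, $u$ extends continuously to $t=T$.

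We call **slice** any function $v=u(\cdot,t)$ with $t$ finite and $t_M\le t\le T$, and we write $h(x)$ for $h(x,t)$. A slice satisfies $|\Delta_pv+|\nabla v|^q|\le C$ in the weak sense. We use the interior $C^{1,\alpha}$ estimate for bounded weak solutions of $|\Delta_pv|\le C(1+|\nabla v|^p)$ [16]. For $t<T$ we have $v\in C^1(\overline\Omega)$ by [10]. Where $\nabla u\ne0$ the equation is locally uniformly parabolic, and $u$ is smooth by the $L^s$ and Schauder theories [11].

**Lemma 2.2.** *There is $\varepsilon_0>0$ with the following property. Let $u(\cdot,t_0)$ be a slice and $y=d(x)\le r_0$. Assume that $|u(\cdot,t_0)-U(d)-m|\le\varepsilon y^\kappa$ in $B_{y/2}(x)$, where $m\in\mathbb R$ and $\varepsilon\le\varepsilon_0$. Then, in $B_{y/4}(x)\times[t_0-y^{2+\sigma},t_0]$,*

$$|\partial_t^iD^j(u-U(d))|\le C_{ij}\,(\varepsilon+y)^{1/2}\,y^{\kappa-j-(2+\sigma)i},\qquad i+j\ge1.$$

*Proof.* The function $V(X,\tau)=y^{-\kappa}(u(x+yX,t_0+y^{2+\sigma}\tau)-m)$ solves the same equation, and $|V_\tau|\le Cy$. For $-2\le\tau\le0$, it is within $C(\varepsilon+y)$ of the rescaled function $U(d)$, and it is locally bounded in $C^{1,\alpha}$ in space. By interpolation, $\nabla V$ is bounded away from $0$ and Hölder continuous in $(X,\tau)$. Schauder estimates then bound all derivatives of $V$. A second interpolation gives the result. ∎

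## 3. A Liouville theorem and the first-order profile

### 3.1. Steady states in a half-space

Put $U_a(y)=U(y+a)-U(a)$ for $0\le a<\infty$, and $U_\infty=0$.

**Lemma 3.1.** *Let $V\in C(\overline{\mathbb R^n_+})\cap C^1(\mathbb R^n_+)$ be a weak solution of $-\Delta_pV=|\nabla V|^q$. Assume that $V=0$ on $\{X_n=0\}$ and $|\nabla V|\le C_0X_n^{-\beta}$. Then $V=U_a(X_n)$ for some $a\in[0,\infty]$.*

*Proof.* For fixed $C_0$, the class of such $V$ is compact in $C^1_{loc}(\mathbb R^n_+)$. It is invariant under horizontal translations and under $V\mapsto\lambda^{-\kappa}V(\lambda\,\cdot)$. Let $m$ be the supremum of

$$|\zeta|^{-\kappa}\big(V(X+\zeta)-V(X)\big)$$

over this class, over $X\in\mathbb R^n_+$ and over horizontal vectors $\zeta\neq0$. Since $|V(X+\zeta)-V(X)|\le C\min(X_n^\kappa,|\zeta|X_n^{-\beta})$, $m$ is finite.

Suppose that $m>0$. By the same bound, the invariances and compactness, $m$ is attained for some $V$ and some $|\zeta|=1$. Let $X$ be any point where $V(X+\zeta)-V(X)=m$. Maximality in $X$ and in $\zeta$ gives

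$$\nabla V(X)=\nabla V(X+\zeta),\qquad \zeta\cdot\nabla V(X+\zeta)=\kappa m\ne0.$$

So $V(\cdot+\zeta)-V$ solves a linear uniformly elliptic equation near $X$. By the strong maximum principle, the set of such points $X$ is open. It is also closed in $\mathbb R^n_+$, which contradicts the boundary condition.

Hence $m=0$ and $V=V(X_n)$. The function $\psi=|V'|^{p-2}V'$ solves $\psi'=-|\psi|^{q/(p-1)}$ on $(0,\infty)$. Negative solutions blow up at a finite point, and the others give $V=U_a$. ∎

### 3.2. Barriers

Fix $x_0\in\partial\Omega$. We use the coordinates $(x',y)$ with $y=d(x)$, and we set $K_r=\{|x'|<r,\ 0<y<r\}$. Let $\ell(x')=\ell(0)+\xi\cdot x'$ be an affine function with $|\xi|\le C$. Unless otherwise stated, $\ell$ is the first-order Taylor polynomial of $g$ at $x_0$. We put $G=g-\ell$.

Let $F$ be the solution near $0$ of

$$\Big(1+\frac{(p-2)F'^2}{F'^2+|\xi|^2}\Big)F''+\Delta d(x_0)\,F'+\big(F'^2+|\xi|^2\big)^{\frac{q-p+2}2}=0,\qquad F(0)=0,\quad F'(0^+)=\infty .\tag{3.1}$$

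Separation of variables gives $F^{(j)}(s)=U^{(j)}(s)(1+O(s^\gamma))$ for $j\le2$, and $F^{(j)}(s)=O(s^{\kappa-j})$ for all $j$. Define

$$N[\phi]=\frac{\Delta_p\phi+|\nabla\phi|^q}{|\nabla\phi|^{p-2}},\qquad \mathcal L_a=\Delta_{x'}+(p-1)\Big(\partial_y^2+\frac{1+\beta}{y+a}\,\partial_y\Big),\qquad\mathcal L=\mathcal L_0 .$$

The next lemma is proved in Appendix 1.

**Lemma 3.2.** *Let $0\le a\le r\le r_0$, $s=y+a$ and $\phi=\ell+F(s)+\chi$. At each point of $K_r$ where $r|\nabla\chi|+r^2|D^2\chi|\le A\le cr^\kappa$, we have $|\nabla\phi|\asymp s^{-\beta}$ and*

$$\big|N[\phi]-\mathcal L_a\chi\big|\le\frac{C}{rs}\big(r^{2+\gamma}+r^\gamma A+r^{-\kappa}A^2\big).$$

If a slice $v$ satisfies $\nabla v=\nabla\phi$ at such a point, then it is smooth nearby, and (2.1) gives

$$|N[v]|\le Cs^\sigma\le Cr^{2+\gamma}/(rs).\tag{3.2}$$

We shall compare slices with the functions $\mathcal U_a=g(x')+F(y+a)-F(a)$.

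**Lemma 3.3.** *There is a constant $\Lambda\ge16$ with the following property. Assume that $r\le r_0$ and*

$$\Lambda\eta^2\le1,\qquad r^2\le E,\qquad (Er^{-\kappa})^{\gamma/2}\le c\eta^4,\qquad |G|\le E\ \text{ for }|x'|\le r.$$

*Let $v$ be a slice, $0\le a\le\eta^2r$ and $|x_1'|\le r/4$. Set $S=\{|x'-x_1'|<\eta r,\ 0<y<\eta^2r\}$, and let $S^+$ be the top of $S$.*

*(i) For either sign, if $\pm(v-\mathcal U_a)\le E$ in $S$, then on the axis $x'=x_1'$ of $S$,*

$$\pm(v-\mathcal U_a)\le\max\Big(0,\ \sup_{S^+}\pm(v-\mathcal U_a)+\Lambda\eta^2E\Big).$$

*(ii) If $|v-\mathcal U_0|\le E$ in $S$, then $\inf_{S^+}(v-\mathcal U_0)\le\Lambda\eta^2E$.*

*Proof.* Let $\phi^\pm=\mathcal U_a\pm\chi_0$, where

$$\chi_0=4E\,\frac{|x'-x_1'|^2}{(\eta r)^2}-\Lambda E\,\frac yr .$$

Then $\chi_0\ge0$ on the bottom of $S$, $\chi_0\ge3E$ on its side, $\chi_0\ge-\Lambda\eta^2E$ on $S^+$, and $\chi_0\le0$ on the axis.

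By interpolation, $|\nabla G|\le CE/r$ in $S$. So Lemma 3.2 applies with $A=C\eta^{-2}E$. With $e=Er^{-\kappa}$ we have $r\le e^{1/2}$, and the bracket in that lemma is at most $C\eta^{-4}e^{\gamma/2}E\le CE$. Since $s\le2\eta^2r$, we obtain

$$\pm N[\phi^\pm]\le(C-\Lambda)E/(rs),$$

with $C$ independent of $\Lambda$. If $\Lambda$ is large, (3.2) shows that $\pm(v-\phi^\pm)$ has no interior maximum in $S$. This gives (i).

Suppose that (ii) fails, and take $a=0$. Then $v-\phi^-$ is positive on the top and on the side of $S$. If $v=u(\cdot,T)$, this remains true for $u(\cdot,t)$ with $t<T$ close to $T$. So we may assume that $v$ is Lipschitz. As $v-\phi^-$ vanishes at $(x_1',0)$, its minimum is attained on the bottom. This is impossible, because $\partial_y\phi^-=+\infty$ there. ∎

### 3.3. Rescaling limits

**Lemma 3.4.** *Let $v_j$ be slices, $x_j\in\partial\Omega$ and $r_j\to0$. In coordinates centered at $x_j$, set $V_j(X)=r_j^{-\kappa}(v_j(r_jX)-g_j(r_jX'))$. Along a subsequence, there is $a\in[0,\infty]$ such that $V_j\to U_a(X_n)$ in $C_{loc}(\overline{\mathbb R^n_+})\cap C^1_{loc}(\mathbb R^n_+)$, and*

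$$r_j^{-\kappa}h_j(x_j)\to U(a).$$

*If $a>0$, then also $(V_j-U_a)/X_n\to0$ uniformly in $K_1$.*

*Proof.* The first convergence follows from Proposition 2.1(iii), interior estimates and Lemma 3.1.

Let $0<a'<a$. Take $\eta=\Lambda^{-1/2}$ and $r=Rr_j$ with $\eta^2R\ge1+a'$. We have $U_{a'}>U_a$ on $(0,\infty)$. Hence, if $E=\varepsilon r^\kappa$ with $\varepsilon$ small and $j$ is large, then $v_j-\mathcal U_{a'r_j}\le E$ in $S$ and $v_j-\mathcal U_{a'r_j}\le-\Lambda\eta^2E$ on $S^+$. This holds for all $|x_1'|\le r_j$. Lemma 3.3(i) gives $V_j\le(1+o(1))U_{a'}$ in $K_1$.

In the same way, $V_j\ge(1-o(1))U_{a''}$ in $K_1$ whenever $a<a''<\infty$. If $a=\infty$, we use instead the bound $V_j\ge-Cr_j^\beta X_n$ from (2.1). The remaining assertions follow. ∎

**Proposition 3.5.** *(i) For each $\varepsilon>0$ there is $C_\varepsilon$ such that every slice satisfies*

$$\big|\nabla v(x)-U'(d+a)\,\nu(\pi x)\big|\le\varepsilon\,U'(d+a)+C_\varepsilon\quad\text{for } d=d(x)\le r_0,\quad a=U^{-1}(h(\pi x)).$$

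*(ii) For each $\varepsilon>0$ there is $r_\varepsilon>0$ such that, if $r\le r_\varepsilon$ and $h(x_0)\le r^2$, then $|v-\ell-F(y)|\le\varepsilon r^\kappa$ in $K_r$.*

*(iii) If slices $v_j$ converge uniformly to a slice $v$, $x_j\to x_0$ and $h_j(x_j)\to0$, then $h(x_0)=0$.*

*Proof.* Assertion (ii) follows from Lemma 3.4 by contradiction, since the limit has $a=0$. In the situation of (iii), it gives $v(x_0+r\nu)\ge g(x_0)+U(r)/2$ for all small $r$. Hence $h(x_0)=0$.

Suppose that (i) fails at points $x_j$, with $C_\varepsilon=j$. Define $r_j\to0$ by

$$U'(r_j)=\max\big(|\nabla v_j(x_j)|,\,U'(d_j+a_j)\big).$$

Then $d_j\le Cr_j$ and $d_j+a_j\ge r_j$. We apply Lemma 3.4 at $\pi x_j$. We may assume that $d_j/r_j\to\bar d$ and $a_j/r_j\to a$, with $\bar d+a\ge1$. To get a contradiction, it suffices to show that $r_j^\beta\nabla v_j(x_j)\to U'(\bar d+a)e_n$.

This is clear if $\bar d>0$. If $\bar d=0$, consider, in Cartesian coordinates with $e_n=\nu(\pi x_j)$,

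$$\hat V_j(X)=r_j^\beta d_j^{-1}\big(v_j(\pi x_j+d_jX)-g_j(\pi x_j)\big).$$

By the last part of Lemma 3.4, $\hat V_j\to U'(a)X_n$ uniformly in $B_{1/2}(e_n)$. By Proposition 2.1(iii), $|\Delta_p\hat V_j|\le C(1+|\nabla\hat V_j|^{p-1})$ there. The interior estimate gives convergence of the gradients at $e_n$. ∎

By (i) and (iii), $h(\cdot,T)$ vanishes on $\Sigma$. It is clearly positive elsewhere, so that

$$\Sigma=\{x\in\partial\Omega;\ h(x,T)=0\}.\tag{3.3}$$

## 4. Second-order expansion in space

Bounded solutions of the linearized equation need no boundary condition at $y=0$. The following lemma is proved in Appendix 2.

**Lemma 4.1.** *Let $W$ be a bounded solution of $\mathcal LW=0$ in $K_r$. Then $W$ is smooth up to $y=0$, $W_y=0$ on $\{y=0\}$, and $|D^jW|\le C_jr^{-j}\sup|W|$ in $K_{3r/4}$.*

For a slice $v$ we write $w=v-\ell-F(y)$. In the next lemma, $\ell$ need not be tangent to $g$.

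**Lemma 4.2.** *Let $c_0=\beta\gamma/80$. Assume that $|w|\le E$ in $K_r$, that $r^2\le E$, and that $e:=Er^{-\kappa}$ is small enough. Put $\varepsilon=e^{c_0}$. Then there is a solution of $\mathcal LW=0$ in $K_{r/2}$ such that $|W|\le E$ and, in $\overline K_{r/4}$,*

$$|w-W|\le C\varepsilon E\quad\text{if }y\ge\varepsilon r,\tag{4.1}$$

$$|h(x')-G(x')+W(x',0)|\le C\varepsilon E,\tag{4.2}$$

$$|w|\le|W|+|G|+C\varepsilon E.\tag{4.3}$$

*Proof.* Put $\eta=e^{\gamma/80}$ and $\lambda=\eta^4$. Then $\varepsilon=\eta^\beta$ and $r\le e^{1/2}$.

*Step 1: above the boundary layer.* In $K_{r/2}\cap\{y\ge\lambda r\}$ we have $E\le e\lambda^{-\kappa}y^\kappa$. So Lemma 2.2 applies and gives $|D^jw|\le C_jy^{\kappa-j}$ for all $j\ge1$. Interpolating between $|w|\le E$ and this bound with $j\ge8/\gamma$, we get

$$y|\nabla w|+y^2|D^2w|\le Ce^{-\gamma/4}E.$$

We use (3.2) and Lemma 3.2 with $a=0$, $\chi=w$ and $A=C\lambda^{-2}e^{-\gamma/4}E$. This yields

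$$|\mathcal Lw|\le C\lambda^{-4}e^{\gamma/4}\frac E{ry}=C\lambda\frac{E}{ry}.$$

Solve $\mathcal LW=0$ in $K_{r/2}\cap\{y>\varsigma\}$ with boundary values $w$, and let $\varsigma\to0$ along a sequence. We obtain a solution in $K_{r/2}$ with $|W|\le E$, equal to $w$ on the top and on the side. Since $\mathcal Ly^{-\beta}=0$ and $\mathcal Ly=(p-1)(1+\beta)/y$, the maximum principle gives

$$|w-W|\le2E(\lambda r/y)^\beta+C\lambda E(1-y/r)\qquad\text{for }y\ge\lambda r.$$

Thus $|w-W|\le C\varepsilon E$ for $y\ge\eta^2r$. This proves (4.1), and (4.3) for such $y$.

*Step 2: the boundary layer.* Fix $|x_1'|\le r/4$ and put $H=G(x_1')-W(x_1',0)$, so that $|H|\le2E$. We apply Lemma 3.3 with $5E$ in place of $E$.

Let $0\le F(a)\le3E$. Then $a\le Ce^{1/\kappa}r\le\eta^2r$. By concavity, $0\le\mathcal U_0-\mathcal U_a\le F(a)$, so $|v-\mathcal U_a|\le5E$ in $S$. On $S^+$ we have $F(y+a)-F(y)\le Cay^{-\beta}\le C\varepsilon E$. The oscillations of $G$ and $W$ on $S$ are $O(\eta E)$. Hence, by Step 1,

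$$v-\mathcal U_a=F(a)-H+O(\varepsilon E)\qquad\text{on }S^+ .$$

Taking $C_1$ large, we draw three conclusions on the axis.

- For $a=0$, Lemma 3.3(ii) gives $H\ge-C\varepsilon E$. Then Lemma 3.3(i) gives $v\le\mathcal U_0+C\varepsilon E$.
- For $F(a)=H_++C_1\varepsilon E$, Lemma 3.3(i) gives $v\ge\mathcal U_a$. Hence $\partial_\nu v(x_1')\ge F'(a)$.
- If $H>C_1\varepsilon E$, take $F(a)=H-C_1\varepsilon E$. Then $v\le\mathcal U_a$, and $\partial_\nu v(x_1')\le F'(a)$.

We have $\frac{p-1}{q-p}F'(a)^{-(q-p)}=F(a)(1+O(a^\gamma))$, and $h\ge0$. So these conclusions imply (4.2). The first two also give $W(x_1',0)-C\varepsilon E\le w\le G(x_1')+C\varepsilon E$ on the axis, which completes the proof of (4.3). ∎

From now on, $\ell$ is tangent to $g$ at $x_0$.

**Proposition 4.3.** *Let $v$ be a slice.*

*(i) If $r\le r_0$ and $h(x_0)\le r^2$, then $|w|\le Cr^2$ in $K_r$.*

*(ii) If $h(x_0)=0$, there is a quadratic form $P$, with coefficients bounded by $C$, such that*

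$$h(x')=G(x')-P(x')+O(|x'|^{2+\alpha})\qquad\text{for }|x'|\le r_0,\tag{4.4}$$

$$v(x',y)-v(0,y)=\xi\cdot x'+P(x')+O(y^{2+\alpha})\qquad\text{for }|x'|\le4y\le r_0.\tag{4.5}$$

*Proof.* Take $\alpha=c_0/2$.

*Step 1: almost quadratic decay.* Let $E=E(r)=r^2+\sup_{K_r}|w|$, for $\sqrt{h(x_0)}\le r\le r_1$. By Proposition 3.5(ii), if $r_1$ is small, Lemma 4.2 applies with $\varepsilon$ as small as we wish.

Put $m=Cr^2+C\varepsilon E$. From (4.2) and $h\ge0$ we get $W(x',0)\le m$ for $|x'|\le r/4$, and $W(0)\ge-m$. Taylor's formula for $W(x',0)+W(-x',0)$ turns this into a lower bound for $W(x',0)$. Since $W_y=0$ on $\{y=0\}$, we obtain

$$\sup_{K_\rho}|W|\le3m+C\rho^2\sup_{K_\rho}|D^2W|,\qquad\rho\le r/4.\tag{4.6}$$

With (4.3) and Lemma 4.1, this gives

$$E(\tau r)\le C(\tau^2+\varepsilon)E(r)+Cr^2,\qquad 0<\tau\le1/4.$$

We fix $\tau$, and then $r_1$, so that $C(\tau^2+\varepsilon)\le\tau^{2-\alpha}$. Iteration yields $E(r)\le Cr^{2-\alpha}$.

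*Step 2: summation.* We apply Lemma 4.2 at the radii $\rho_i=2^{-i}r_1\ge\sqrt{h(x_0)}$, with $E=C\rho_i^{2-\alpha}$. We obtain functions $W_i$, and now $\varepsilon E\le C\rho_i^{2+\alpha}$.

By (4.1) and the gradient bound in Lemma 4.1, $|W_{i+1}-W_i|\le C\rho_i^{2+\alpha}$ in $K_{\rho_i/8}$. Lemma 4.1 then gives

$$|D^j(W_{i+1}-W_i)|\le C\rho_i^{2+\alpha-j}\quad\text{in }K_{\rho_i/16},\qquad j\le3.\tag{4.7}$$

Summing, we find $|D^2W_i|\le C$ and $|D^3W_i|\le C\rho_i^{\alpha-1}$ in $K_{\rho_i/8}$. By (4.6), $|W_i|\le C\rho_i^2$ there. Now (i) follows from (4.3).

Assume that $h(x_0)=0$. Then $W_i(0)$ and $\nabla W_i(0)$ tend to $0$. By (4.7), they are $O(\rho_i^{2+\alpha})$ and $O(\rho_i^{1+\alpha})$, and $D^2W_i(0)$ converges at the rate $\rho_i^\alpha$. The mixed derivatives $\nabla_{x'}\partial_yW_i(0)$ vanish. Therefore

$$W_i=P(x')+c'y^2+O(\rho_i^{2+\alpha})\qquad\text{in }K_{\rho_i/8},$$

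with $P$ and $c'$ independent of $i$. Now (4.2) gives (4.4), and (4.1) gives (4.5). ∎

## 5. Comparison of two solutions near a blow-up point

Let $u,\tilde u$ be two solutions, and let $t_0\in[2t_M,T]$ and $\tilde t_0\in[2t_M,\tilde T]$ be finite. In this section we translate the two time variables so that both $t_0$ and $\tilde t_0$ become $0$. We put $z=\tilde u-u$. For some $x_0\in\partial\Omega$ and $\delta\in[0,r_0^2]$, we assume that

$$|z|\le\delta\ \text{ in }\Omega\times[-t_M,0],\qquad h(x_0,0)\le\delta .\tag{5.1}$$

Set $b=\beta/2$ and

$$R=|x'|^2+y^2+|t|+\delta,\qquad\mathcal R=\{(R/y)^b<5\},\qquad\Gamma_r=\mathcal R\cap\big(K_r\times(-r^{2+\sigma},0]\big),$$

$$\Pi_r=\Big\{|x'|<\tfrac r2,\ \ \tfrac r4<y<\tfrac r2,\ \ -\tfrac34r^{2+\sigma}<t<-\tfrac12r^{2+\sigma}\Big\}.$$

By Proposition 4.3(i) and (2.1), both $u$ and $\tilde u$ are within $CR$ of $\ell+F(y)$. In $\mathcal R$ we have $R\le Cy$. So Lemma 2.2 applies to both solutions at each point of $\Gamma_{r_0}$, with $\varepsilon=Cy^\gamma$.

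We subtract the two equations in nondivergence form and divide by $U'(y)^{p-2}$. This gives $Lz=0$ in $\Gamma_{r_0}$, where

$$L=U'(y)^{2-p}\partial_t-\mathcal L-\mathcal E,\qquad|\mathcal E\phi|\le Cy^{\gamma/2}\big(|D^2\phi|+y^{-1}|\nabla\phi|\big),\tag{5.2}$$

and $\mathcal E$ is a linear second-order operator with smooth coefficients. Indeed, the linearization of $\Delta_pv+|\nabla v|^q$ at $U(y)$ in a half-space is exactly $U'^{\,p-2}\mathcal L$. Note that $U'(y)^{2-p}=cy^\sigma$.

When $\tilde u=u$ and $\delta=0$, we write $L_0$ for $L$. It is the linearized operator at $u$, and $L_0u_t=0$.

We first construct a supersolution which is large on $\partial\mathcal R$. We have

$$\mathcal Ly^{-b}=-(p-1)b(\beta-b)y^{-b-2},\qquad\mathcal Ly^b=(p-1)b(\beta+b)y^{b-2}.$$

Since $|\nabla R|\le2\sqrt R$ and $y\le\sqrt R$, it follows that

$$L(R/y)^b\ge(R/y)^b\big(cy^{-2}-Cy^{-1}R^{-1/2}\big)\ge-Cy^{b-2}.$$

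Hence, for a large constant $A$ and for $r\le r_0$, the function $\Xi=(R/y)^b-Ay^b$ satisfies

$$L\Xi\ge0\ \text{ and }\ \Xi\ge-Ar^b\ge-1\ \text{ in }\Gamma_r,\qquad\Xi\ge4\ \text{ on }\partial\mathcal R\cap\overline\Gamma_r\cap\{y>0\}.\tag{5.3}$$

**Lemma 5.1.** *There are $\tau,c_1\in(0,1/8)$ with the following property. Let $\sqrt\delta\le r\le r_0$, and let $Z\ge0$ satisfy $LZ\ge0$ in $\Gamma_r$. Assume that $Z\ge m$ on half of $\Pi_r$, in measure, and that $\liminf Z\ge m$ on $\partial\mathcal R\cap\{y>0\}$. Then $Z\ge c_1m$ in $\Gamma_{\tau r}$.*

*Proof.* In $S_r=\Gamma_r\cap\{|x'|<r/2,\ y<\tau r,\ t>-r^{2+\sigma}/4\}$, consider

$$\phi=1-\tau+\frac yr-\frac{4|x'|^2}{r^2}+\frac{4t}{r^{2+\sigma}}.\tag{5.4}$$

By (5.2), $L\phi\le Cr^{-2}-2c/(ry)\le-c/(ry)$ for all small $\tau$. Moreover $\phi\le1$, $\phi\le0$ on the lateral and initial faces of $S_r$, and $\phi\ge1/2$ in $\Gamma_{\tau r}$.

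If $r_0$ is small, the part $\{y>\tau r/2\}$ of $K_r\times(-r^{2+\sigma},0]$ lies in $\mathcal R$. There, after rescaling, $L$ is uniformly parabolic with bounded coefficients. The Krylov–Safonov weak Harnack inequality [11] gives $Z\ge2c_1m$ on the top $\{y=\tau r\}$ of $S_r$. The maximum principle then gives $Z\ge2c_1m\phi$ in $S_r$. If $\delta=0$, we apply it for $t<0$ and pass to the limit. ∎

**Lemma 5.2.** *Let $\delta=0$, $\tilde u=u$ and $r\le r_0$. Assume that $Y\ge0$ and $L_0Y\ge0$ in $\Gamma_r$, and that $Y>0$ in $\Pi_r$. Then $\liminf_{y\to0}Y(0,y,0)>0$.*

*Proof.* Choose $m>0$ such that $Y\ge m$ on half of $\Pi_r$. We apply Lemma 5.1 to $Y+m(\Xi+Ar^b)$. Since $\Xi(0,y,0)\to0$, the lower limit is at least $m(c_1-Ar^b)$. This is positive if $r_0$ is small. ∎

The following formula is the main tool for the rest of the paper.

**Proposition 5.3.** *Assume (5.1). For $\sqrt\delta\le r\le r_0$ and $|x'|\le r$,*

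$$(\tilde h-h)(x',0)=(\tilde g-g)(x')-z(0,r,0)+O\big(\delta r^\alpha\big)+O\big((\delta+|x'|^2)^{1+\alpha/2}\big).\tag{5.5}$$

*Proof.* We may assume that $\delta>0$.

*Step 1: decay of the oscillation.* Put

$$m_-=\inf_{\Gamma_r}(z+\delta\Xi)\ge-2\delta,\qquad m_+=\sup_{\Gamma_r}(z-\delta\Xi)\le2\delta,\qquad\omega(r)=m_+-m_- .$$

The functions $z+\delta\Xi-m_-$ and $m_+-z+\delta\Xi$ are nonnegative supersolutions in $\Gamma_r$. By (5.3), both are at least $\omega(r)$ on $\partial\mathcal R$, and their sum is at least $\omega(r)-2A\delta r^b$. So one of them is at least $\omega(r)/2-A\delta r^b$ on half of $\Pi_r$. Lemma 5.1 gives

$$\omega(\tau r)\le(1-c_1/2)\,\omega(r)+C\delta r^b.$$

Hence $\omega(r)\le C\delta r^\alpha$ for $r\ge\sqrt\delta$. For any two points $P_1,P_2\in\Gamma_r$, we conclude that

$$|z(P_1)-z(P_2)|\le C\delta r^\alpha+\delta\,(R/y)^b(P_1)+\delta\,(R/y)^b(P_2).\tag{5.6}$$

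*Step 2: passage to the boundary.* Let $\rho=4(\delta+|x'|^2)^{1/2}\le6r$. We apply Lemma 4.2 at the radius $\rho$ to $u(\cdot,0)$ and to $\tilde u(\cdot,0)$, with the same $\ell$ and with $E=C\rho^2$. Then $\rho^{1/2}\le\varepsilon\le C\rho^{c_0}$. By (4.1), (4.2) and Lemma 4.1,

$$h(x',0)=g(x')+F(\varepsilon\rho)-u(x',\varepsilon\rho,0)+O(\rho^{2+\alpha}),$$

and the same holds for $\tilde u$. We subtract the two identities. It remains to apply (5.6) in $\Gamma_{7r}$ to $P_1=(x',\varepsilon\rho,0)$ and $P_2=(0,r,0)$. At both points, $R/y\le Cr^{1/2}$. ∎

## 6. Profile and rate: proof of Theorem 1.1

We return to the original time variable. For $x_0\in\Sigma$, write $x_r=x_0+r\nu(x_0)$. For small $r$, $u$ is smooth near $(x_r,T)$ by Lemma 2.2.

*Proof of (i).* By (3.3), we may apply Proposition 5.3 with $\tilde u=u$, $t_0=T$, $\tilde t_0=T-s$ and $\delta=Cs$. For fixed small $r$, as $(x',s)\to0$,

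$$h(x',T-s)=h(x',T)+s\,u_t(x_r,T)+O(sr^\alpha)+o(s+|x'|^2).\tag{6.1}$$

Take $x'=0$. The upper and lower limits of $h(x_0,T-s)/s$ differ by at most $Cr^\alpha$, for every small $r$. So the limit $\theta(x_0)\ge0$ exists, and

$$|\theta(x_0)-u_t(x_r,T)|\le Cr^\alpha.\tag{6.2}$$

With $P$ given by Proposition 4.3(ii) for $u(\cdot,T)$, define

$$Q(x')=\tfrac12D^2g(0)[x',x']-P(x').\tag{6.3}$$

Then (4.4), (6.1) and (6.2) give (1.3), and $Q\ge0$ because $h\ge0$. In particular $h\to0$ at $(x_0,T)$. So (1.4) follows from Proposition 3.5(i).

*Proof of (ii).* The continuity of $\theta$ follows from (6.2). By (1.3), $\min h(\cdot,T-s)\le(\theta_*+o(1))s$.

For the converse, let $s_j\to0$ and let $x_j$ minimize $h(\cdot,T-s_j)$. By Proposition 3.5(iii), we may assume that $x_j\to x_0\in\Sigma$. We apply Proposition 5.3 at $x_j$, with $\tilde u=u$, $t_0=T-s_j$, $\tilde t_0=T$ and $\delta=Cs_j$. It gives

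$$0\le h(x_j,T)=h(x_j,T-s_j)-s_j\,u_t(x_r,T)+O(s_jr^\alpha)+o(s_j).$$

By (6.2), $\liminf h(x_j,T-s_j)/s_j\ge\theta(x_0)\ge\theta_*$. Thus $\min h(\cdot,T-s)/s\to\theta_*$. Proposition 3.5(i) gives $\|\nabla u(t)\|_\infty\sim\max_{\partial\Omega}\partial_\nu u(\cdot,t)$, and (1.5) follows. ∎

## 7. Stability and genericity of the rate: proof of Theorem 1.2

**Lemma 7.1.** *Let $\varphi_j\to\varphi$ uniformly, with bounded $C^2$ norms, and let $T=T(\varphi)<\infty$.*

*(i) For each $T'<T$ and all large $j$, we have $T_j>T'$, and $\nabla u_j$ is bounded on $\Omega\times[t_M,T']$ uniformly in $j$.*

*(ii) Assume that $\theta_*(\varphi)>0$. Then $T_j\to T$. If $x_j\in\Sigma(\varphi_j)$ and $x_j\to x_0$, then $x_0\in\Sigma(\varphi)$, $\theta_j(x_j)\to\theta(x_0)$, and the forms $P_j$ at $x_j$ converge to the form $P$ at $x_0$.*

*Proof.* (i) Otherwise, by Proposition 3.5(i) and (iii), $h$ would vanish somewhere at a time $t\le T'$. This is impossible.

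(ii) Fix $x_0\in\Sigma(\varphi)$ and a small $r$. Suppose that $T_j\ge T+s$ along a subsequence, for some $s>0$. We may take $s$ as small as we wish. By Lemma 2.2, $|\partial_t^2u_j(x_r,t)|\le C(r)$ for $|t-T|\le s$ and $j$ large. Using (6.2), we get

$$\liminf_j\big(u_j(x_r,T+s)-u(x_r,T)\big)\ge u(x_r,T)-u(x_r,T-s)-C(r)s^2\ge s(\theta_*-Cr^\alpha)-C(r)s^2 .$$

We apply Proposition 5.3 with $\tilde u=u_j$, $t_0=T$, $\tilde t_0=T+s$ and $\delta=Cs$. Since $\tilde h\ge0$, it gives

$$s(\theta_*-Cr^\alpha)\le C(r)s^2+Cs^{1+\alpha/2}.$$

This is false if we first take $r$ small and then $s$ small. Hence $T_j\to T$, and $u_j(\cdot,T_j)\to u(\cdot,T)$ uniformly.

Now let $x_j\in\Sigma(\varphi_j)$ tend to some $x_0$. Proposition 3.5(iii) gives $x_0\in\Sigma(\varphi)$. Lemma 2.2 gives $\partial_tu_j(x_j+r\nu,T_j)\to u_t(x_r,T)$. Since the constants in (6.2) and (4.5) are uniform, $\theta_j(x_j)\to\theta(x_0)$ and $P_j\to P$. ∎

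Theorem 1.2(i) follows from this lemma.

*Proof of Theorem 1.2(ii).* Let $u^\lambda$ be the solution with data $\lambda\varphi$. For $\lambda\ge1$, the function $\lambda u(x,\lambda^{p-2}t)$ is a subsolution with these data. Hence

$$u^\lambda(x,t)\ge\lambda u(x,\lambda^{p-2}t),\qquad T(\lambda\varphi)\le\lambda^{2-p}T(\varphi).\tag{7.1}$$

The second inequality follows from the first by comparing normal derivatives at a GBU point.

So $\lambda\mapsto T(\lambda\varphi)$ is nonincreasing, and it is differentiable almost everywhere on the half-line where it is finite. Consider a point of differentiability. After renaming the data, we may assume that it is $\lambda=1$. Then, for some $B>0$,

$$T((1+\varepsilon)\varphi)>T-B\varepsilon\qquad\text{for all small }\varepsilon>0.$$

Suppose that $\theta(x_0)=0$ at some $x_0\in\Sigma$. Put

$$Z_\varepsilon(x,t)=\varepsilon^{-1}\big(u^{1+\varepsilon}(x,t-B\varepsilon)-u(x,t)\big),\qquad B\varepsilon\le t\le T.$$

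These functions are uniformly bounded. We are in the setting of Section 5, with $t_0=T$ and $\delta=C\varepsilon$. By Schauder estimates, a subsequence converges locally uniformly, up to $t=T$, to a solution $Z$ of $L_0Z=0$ in $\Gamma_{r_0}$. Formula (5.5) at $x'=0$, together with $\tilde h\ge0$, gives

$$Z(x_r,T)\le g(x_0)+Cr^\alpha.\tag{7.2}$$

By (7.1),

$$Y:=Z-u-\big((p-2)t-B\big)u_t\ge0 .$$

The linearized operator at $u$ maps $u$ itself to $u_t-(p-1)\Delta_pu-q|\nabla u|^q=-(p-2)u_t-(q-p+1)|\nabla u|^q$. Since $L_0u_t=0$, we find

$$L_0Y=(q-p+1)\,U'(y)^{2-p}\,|\nabla u|^q>0 .$$

Thus $Y$ has no interior zero. By Lemma 5.2, $\liminf_{r\to0}Y(x_r,T)>0$. But (7.2) and (6.2) with $\theta(x_0)=0$ give $\limsup_{r\to0}Y(x_r,T)\le0$, a contradiction. ∎

*Proof of Theorem 1.2(iii).* Suppose that $\theta(x_0)=0$. By (6.2) and Lemma 5.2, $u_t$ vanishes somewhere in $\Pi_r$, for every small $r$. By (1.4), $\nabla u\neq0$ in $(\Omega\cap B_\rho(x_0))\times(T-\rho,T)$ for some small $\rho$. The strong maximum principle gives $u_t\equiv0$ in this set. This contradicts $x_0\in\Sigma$. ∎

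## 8. Generic single-point blow-up: proof of Theorem 1.3

We first show that a small dip of the data at one GBU point removes the GBU points away from the dip.

**Lemma 8.1.** *Let $x_0\in\Sigma(\varphi)$, and let $\rho>0$ be small. Let $\psi_j\in C^\infty_c(B_\rho(x_0))$ be bounded in $C^2$, with*

$$-\delta_j=\psi_j(x_0)\le\psi_j\le0,\qquad 0<\delta_j\to0 .$$

*Then, for large $j$, $T(\varphi+\psi_j)<T(\varphi)$ and $\Sigma(\varphi+\psi_j)\subset\operatorname{supp}\psi_j$.*

*Proof.* Suppose that $T_j\ge T$ along a subsequence. By comparison,

$$Z_j=1+\delta_j^{-1}(u_j-u)\in[0,1].$$

By (1.4), $|\nabla u|\ge1$ in $\mathcal N=(\Omega\cap B_{2\rho}(x_0))\times(T-\rho,T)$. In $\mathcal N$, $Z_j$ solves an equation

$$\partial_tZ_j=\nabla\cdot(A_j\nabla Z_j)+b_j\cdot\nabla Z_j,\qquad A_j\ge c\,(|\nabla u|+|\nabla u_j|)^{p-2}I\ge cI .$$

By Lemma 7.1(i), $A_j$ and $b_j$ are bounded for $t\le T'<T$, uniformly in $j$.

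We have $Z_j=1$ on $\partial\Omega\setminus B_\rho(x_0)$. By the De Giorgi–Nash boundary estimate [11], $Z_j\ge1/2$ in a fixed open subset of $\mathcal N\cap\{t<T-\rho/2\}$. Harnack's inequality then bounds $Z_j$ from below on compact subsets of $\mathcal N\cap\{t>T-\rho/2\}$.

As in Section 7, a subsequence of $Z_j$ converges to a solution $Z\ge0$ of $L_0Z=0$ in $\Gamma_{r_0}$. This solution is positive in $\Pi_r$ for small $r$. On the other hand, (5.5) gives

$$0\le h_j(x_0,T)=-\delta_j\,Z_j(x_r,T)+O(\delta_jr^\alpha)+o(\delta_j).$$

So $Z(x_r,T)\le Cr^\alpha$, which contradicts Lemma 5.2. Hence $T_j<T$.

At a boundary point outside $\operatorname{supp}\psi_j$, we have $u_j=u$. Since $u_j\le u$, we get $\partial_\nu u_j\le\partial_\nu u<\infty$ there at time $T_j$. We conclude by (3.3). ∎

Put $\mathcal B=\{\varphi\in X;\ T(\varphi)<\infty\}$. By Theorem 1.2(ii) and (7.1), the data with $\theta_*>0$ are dense in $\mathcal B$ for the topology of $X$.

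*Proof of Theorem 1.3(ii).* For $m\ge1$, let $\mathcal O_m$ be the set of $\varphi\in\mathcal B$ with $\theta_*>0$ and $\operatorname{diam}\Sigma<1/m$. It is open by Lemma 7.1. It is dense in $\mathcal B$ by Lemmas 7.1 and 8.1, applied to $\psi_j=\psi/j$ with $\psi$ of small support. So the sets $\mathcal O_m\cup(X\setminus\overline{\mathcal B})$ are open and dense in $X$. Their intersection has the required property. ∎

*Proof of Theorem 1.3(i).*

*Openness.* Let $\varphi$ have simple blow-up at $x_0$, and let $\varphi_j\to\varphi$ in $C^2$. By Lemma 7.1, $T_j<\infty$ and $\theta_*(\varphi_j)>0$ for large $j$, and $\Sigma(\varphi_j)$ shrinks to $x_0$. Take $x_j\in\Sigma(\varphi_j)$. We have $P_j\to P$, and the functions $D^2g_j$ converge uniformly. So (4.4) and (6.3) give

$$h_j(x',T_j)\ge c|x'|^2$$

in a neighborhood of $x_j$ of fixed size. Hence $\Sigma(\varphi_j)=\{x_j\}$, and the blow-up is simple.

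*Density.* We may start from $\varphi\in\mathcal B$ with $\theta_*>0$. Fix $x_0\in\Sigma$ and $\varepsilon>0$. Choose $\psi\in C_c^\infty(B_1)$ with $-1<\psi\le0$ away from the origin, and $\psi(x)=|x|^2-1$ for $|x|\le1/2$. Put

$$\psi_r(x)=\varepsilon r^2\,\psi\Big(\frac{x-x_0}r\Big),\qquad\|\psi_r\|_{C^2}\le C\varepsilon .$$

We show that $\varphi+\psi_r$ has simple blow-up for small $r$. Denote the associated objects by $u_r,T_r,h_r,g_r$. By Lemmas 7.1 and 8.1, $s:=T-T_r$ is positive and tends to $0$, $\theta_*(\varphi+\psi_r)>0$, and all GBU points of $u_r$ lie in $B_r(x_0)$. Let $\bar x_r$ be any of them.

We apply Proposition 5.3 at $x_0$, with $\tilde u=u_r$, $t_0=T$, $\tilde t_0=T_r$ and $\delta=C(s+r^2)$. For $x\in\partial\Omega\cap B_r(x_0)$ and $\sqrt\delta\le\rho\le r_0$, it gives

$$h_r(x,T_r)=h(x,T)+\psi_r(x)-\big(u_r(x_\rho,T_r)-u(x_\rho,T)\big)+O(\delta\rho^\alpha)+o(\delta).\tag{8.1}$$

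First take $x=\bar x_r$ and $\rho$ small and fixed. Since $|u_r-u|\le\varepsilon r^2$, (6.2) gives

$$0\ge s\big(\theta_*-C\rho^\alpha-o(1)\big)-Cr^2.$$

Hence $s=O(r^2)$, and so $\delta=O(r^2)$.

Next take $\rho=\sqrt\delta$, and subtract (8.1) at $x_0$ from (8.1) at $\bar x_r$. We get

$$0\ge h_r(\bar x_r,T_r)-h_r(x_0,T_r)\ge\psi_r(\bar x_r)-\psi_r(x_0)+o(r^2).$$

Therefore $|\bar x_r-x_0|=o(r)$, uniformly over the GBU points of $u_r$.

In $B_{r/2}(x_0)$ we have $g_r=g+\varepsilon|x-x_0|^2-\varepsilon r^2$. By Lemma 7.1(ii), the forms $P_r$ at $\bar x_r$ converge to $P$. The constant in (4.4) depends only on the $C^2$ norm of the data. Thus, in coordinates centered at $\bar x_r$ and uniformly for $|x'|\le r/4$,

$$h_r(x',T_r)=Q_{x_0}(x')+(\varepsilon+o(1))|x'|^2\ge\tfrac\varepsilon2|x'|^2 .$$

So $\bar x_r$ is the only GBU point, and its quadratic form is positive definite. Since $\varepsilon$ is arbitrary, the theorem is proved. ∎

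## 9. Zero boundary values in a ball: proof of Theorem 1.4

By uniqueness, $u$ is invariant under the orthogonal maps fixing $e_n$. Comparing $u$ with its reflections in half-balls, we see that it remains nondecreasing in $x_n$ on each sphere. Hence $\Sigma$ is a closed cap centered at $e_n$, possibly a point. Also $Q:=Q_{e_n}$ is a multiple of $|x'|^2$. By (1.3), it suffices to prove that $Q\ne0$.

We use the notation of Section 5 at $(e_n,T)$, with $\delta=0$. The function $Y=x_1\partial_nu-x_n\partial_1u$ solves the linearized equation, and $Y\ge0$ for $x_1>0$. Let $x'_1$ be the corresponding normal coordinate, and put

$$m(r)=\inf\big\{Y;\ (x',y,t)\in\Pi_r,\ x_1'>r/4\big\}.$$

*Step 1: $m(r)>0$ for small $r$.* By (1.4), there is a neighborhood $\mathcal N=\{|x|>1-\rho,\ x_n/|x|>\rho'\}$ of $\Sigma$ in $\overline\Omega$ such that $\nabla u\ne0$ in $\mathcal N$ for $t$ close to $T$. Since $\Sigma\neq\partial\Omega$, this neighborhood contains boundary points outside $\Sigma$.

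Suppose that $m(r)=0$ for arbitrarily small $r$. The strong maximum principle gives $Y\equiv0$ in $\mathcal N\cap\{x_1>0\}$ for $t$ close to $T$. Then $u$ is radial in $\mathcal N$, so that $\mathcal N\cap\partial\Omega\subset\Sigma$. This is a contradiction.

*Step 2: a lower bound for $m(r)$.* We use $S_r$, $\tau$ and $\phi$ from the proof of Lemma 5.1. Harnack's inequality and the Hopf lemma, in the uniformly parabolic region $\{y>\tau r/2\}$, give $Y\ge c\,m(r)\,x_1'/r$ on the top of $S_r\cap\{x_1'>0\}$. Consider

$$\psi=\frac{x_1'}r\,\phi-C_1r^{\gamma/2}\Big(1-\frac yr\Big)-\Xi-Ar^b .$$

If $\tau$ is small enough, (5.2) gives

$$L_0(x_1'\phi)\le x_1'\big(L_0\phi+16r^{-2}\big)+Cr^{\gamma/2}/y\le Cr^{\gamma/2}/y .$$

So $L_0\psi\le0$ in $S_r\cap\{x_1'>0\}$ for $C_1$ large. Moreover $\psi\le x_1'/r$ on the top of this set, and $\psi\le0$ on the rest of its parabolic boundary. Hence $Y\ge c\,m(r)\,\psi$ there.

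For fixed $\tau'\le\tau$, we have $\psi\ge\tau'/8-o(1)$ on $\Pi_{\tau'r}\cap\{x_1'>\tau'r/4\}$ as $r\to0$. We choose $\tau'$ so small that $c\tau'/10\ge\tau'^{\,1+\alpha/2}$. Then, for all small $r$,

$$m(\tau'r)\ge\tau'^{\,1+\alpha/2}\,m(r).$$

Thus $m(r)\ge c'r^{1+\alpha/2}$ along a sequence $r\to0$, with $c'>0$.

*Step 3: conclusion.* Suppose that $Q=0$. Then $P=0$, because $g=0$. On the line $x'=(x_1',0)$ we have $Y=-\partial u/\partial x_1'$. We integrate along this line in $\Pi_r$, and use (4.5), (2.1) and $\alpha\le\sigma$. This gives $r\,m(r)\le Cr^{2+\alpha}$, which contradicts Step 2. So $Q\ne0$.

*Step 4: an example.* Let $\zeta(|x|)\ge0$ be smooth, radially nonincreasing and supported in $B_{1/2}$. By Proposition 2.1(iv), we may take it so large that the corresponding solution in the unit ball blows up. That solution is radial, so every boundary point is a GBU point. For $\lambda\in[1,2]$, set

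$$\varphi(x)=\lambda\,\varepsilon^\kappa\,\zeta\big(|x-(1-\varepsilon)e_n|/\varepsilon\big).$$

These data have the required symmetry. The solution $u$ lies above the rescaled radial solution in $B_\varepsilon((1-\varepsilon)e_n)$, a ball tangent to $\partial\Omega$ at $e_n$. Hence $T<\infty$.

For small $\varepsilon$, $\varphi$ lies below the steady state $U_1(x_n+1)$, and so does $u$. Hence $-e_n\notin\Sigma$. By the first part of the theorem and Theorem 1.2(ii), the blow-up is simple for almost every $\lambda\in[1,2]$. Openness follows from Theorem 1.3(i). ∎

## Appendix 1. Proof of Lemma 3.2

In $K_r$, the metric induced on the level sets of $d$ is $\delta_{ij}+O(r)$, with Christoffel symbols $O(r)$. The second fundamental form of these level sets is bounded, and $\Delta d=\Delta d(x_0)+O(r)$.

Put $f=F'(s)\asymp s^{-\beta}$, $B=A/r\le cr^{-\beta}$ and $k=q-p+2=1+1/\beta$. Let $\zeta$ be the tangential gradient of $\phi$. Then

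$$\phi_y=f+\chi_y\asymp f,\qquad|\zeta|^2=|\xi|^2+O(r+B+B^2),\qquad|\zeta|/f\le Cr^\beta(1+B)\le C.$$

Let $\Theta(m,\varsigma)=1+(p-2)m^2/(m^2+\varsigma)$, and let $\Delta_y$ be the Laplace–Beltrami operator of the level set $\{d=y\}$. We have

$$N[\phi]=\Theta(\phi_y,|\zeta|^2)\,\phi_{yy}+(\Delta d)\phi_y+\Delta_y\phi+(\phi_y^2+|\zeta|^2)^{k/2}+(p-2)\,\frac{2\phi_y\nabla^2\phi(\nu,\zeta)+\nabla^2\phi(\zeta,\zeta)}{|\nabla\phi|^2}.$$

Here $\nabla^2\phi(\nu,\zeta)=O(|\zeta|(B/r+|\zeta|))$ and $\nabla^2\phi(\zeta,\zeta)=O(|\zeta|^2(B/r+f))$. So the last term is $O\big(r^\beta(1+B)(B/r+1+B)\big)$. For the other terms, Taylor's formula gives

$$\begin{aligned}
\Theta(\phi_y,|\zeta|^2)\,F''&=\Theta(f,|\xi|^2)\,F''+O\big(s^{\beta-1}(r+B+B^2)\big),\\
\Theta(\phi_y,|\zeta|^2)\,\chi_{yy}&=(p-1)\chi_{yy}+O\big(r^\beta(1+B)B/r\big),\\
(\Delta d)\phi_y&=\Delta d(x_0)f+O(rs^{-\beta}+B),\\
\Delta_y\phi&=\Delta_{x'}\chi+O(r+B),\\
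(\phi_y^2+|\zeta|^2)^{k/2}&=(f^2+|\xi|^2)^{k/2}+kf^{k-1}\chi_y+O\big(s^{\beta-1}(r+B+B^2)\big).
\end{aligned}$$

Moreover, $kf^{k-1}=(p-1)(1+\beta)s^{-1}(1+O(s^\gamma))$.

The main terms that do not involve $\chi$ cancel by (3.1). Those that involve $\chi$ add up to $\mathcal L_a\chi$. Since $s\le2r$, each error is at most

$$Cs^{-1}\big(r^{1+\gamma}+r^\gamma B+r^\beta B^2\big),$$

which is the stated bound. ∎

## Appendix 2. Proof of Lemma 4.1

We use Brandt's reflection argument [4]. Write $x'=(x_1,\hat x)$, and suppose that $\mathcal LW=0$ and $|W|\le1$ in $\{|x_1|\le1,\ |\hat x|\le1,\ 0<y\le2\}$. For a large constant $\Lambda'$ and any $\varepsilon>0$, the function

$$\Lambda'x_1(2-x_1)+|\hat x|^2+(y-1)_+^3+\varepsilon y^{-\beta}$$

is a supersolution of $\mathcal L$ in the part $\{x_1>0\}$ of this set. On the boundary of that part, and near $y=0$, it dominates $\frac12|W(x_1,\hat x,y)-W(-x_1,\hat x,y)|$. By the maximum principle, it does so everywhere. Letting $\varepsilon\to0$, we get $|\partial_1W(0,y)|\le2\Lambda'$ for $y\le1$.

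By scaling, translation in $x'$ and interior estimates, $\nabla_{x'}W$ is bounded in every smaller cylinder. Its components are again solutions. So all tangential derivatives satisfy the stated bounds.

The equation reads $(p-1)(y^{1+\beta}W_y)_y=-y^{1+\beta}\Delta_{x'}W$. Since $W$ is bounded, $y^{1+\beta}W_y\to0$ as $y\to0$. Therefore

$$W_y(x',y)=-\frac y{p-1}\int_0^1s^{1+\beta}\,\Delta_{x'}W(x',sy)\,ds .$$

We apply this formula to $W$ and to its tangential derivatives. By induction, all derivatives satisfy the stated bounds, and $W_y=0$ on $\{y=0\}$. ∎

## References

[1] A. Attouchi, Well-posedness and gradient blow-up estimate near the boundary for a Hamilton–Jacobi equation with degenerate diffusion, *J. Differential Equations* 253 (2012); arXiv:1201.3566.

[2] A. Attouchi, Ph. Souplet, Single point gradient blow-up on the boundary for a Hamilton–Jacobi equation with $p$-Laplacian diffusion, *Trans. Amer. Math. Soc.* 369 (2017); arXiv:1404.5386.

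[3] A. Attouchi, Ph. Souplet, Gradient blow-up rates and sharp gradient estimates for diffusive Hamilton–Jacobi equations, *Calc. Var. Partial Differential Equations* 59 (2020), 153.

[4] A. Brandt, Interior estimates for second-order elliptic differential (or finite-difference) equations via the maximum principle, *Israel J. Math.* 7 (1969).

[5] L. Caffarelli, Interior a priori estimates for solutions of fully non-linear equations, *Ann. of Math.* 130 (1989).

[6] C. Esteve, Single-point gradient blow-up on the boundary for diffusive Hamilton–Jacobi equation in domains with non-constant curvature, *J. Math. Pures Appl.* 137 (2020).

[7] R. Filippucci, P. Pucci, Ph. Souplet, A Liouville-type theorem in a half-space and its applications to the gradient blow-up behavior for superquadratic diffusive Hamilton–Jacobi equations, *Comm. Partial Differential Equations* 45 (2020).

[8] M. A. Herrero, J. J. L. Velázquez, Generic behaviour of one-dimensional blow up patterns, *Ann. Scuola Norm. Sup. Pisa* 19 (1992).

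[9] Y. Li, Ph. Souplet, Single-point gradient blow-up on the boundary for diffusive Hamilton–Jacobi equations in planar domains, *Comm. Math. Phys.* 293 (2010).

[10] G. M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, *Nonlinear Anal.* 12 (1988).

[11] G. M. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.

[12] N. Mizoguchi, Ph. Souplet, Complete classification of gradient blow-up and recovery of boundary condition for the viscous Hamilton–Jacobi equation, arXiv:2110.12934.

[13] A. Porretta, Ph. Souplet, The profile of boundary gradient blow-up for the diffusive Hamilton–Jacobi equation, *Int. Math. Res. Not.* (2017); arXiv:1508.06766.

[14] O. Savin, Small perturbation solutions for elliptic equations, *Comm. Partial Differential Equations* 32 (2007).

[15] M. Struwe, The existence of surfaces of constant mean curvature with free boundaries, *Acta Math.* 160 (1988).

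[16] P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, *J. Differential Equations* 51 (1984).

[17] X.-J. Wang, Schauder estimates for elliptic and parabolic equations, *Chinese Ann. Math. Ser. B* 27 (2006).
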